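\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title{Good Locally Testable Codes\\ on Ramanujan complexes and other buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The first locally testable codes with constant rate, distance and locality live on square complexes, where the code around a vertex is a tensor code. Dinur, Evra, Livne, Lubotzky and Mozes found them after trying to build such codes on Ramanujan complexes. That attempt stopped at the link of a vertex, which is a projective plane. They asked for a base code that makes the code on this link locally testable, and asked the same for spherical buildings of higher dimension.

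We give such base codes, of rate arbitrarily close to $1$, in every dimension and for every split Lie type, over fields that have a suitable subfield. As a result, every finite quotient of the corresponding Bruhat--Tits building, Ramanujan or not, carries a locally testable code of rate close to $1$ with constant distance and locality. The same codes are locally correctable with $N^{\varepsilon}$ queries. The role of the tensor structure is taken over by the small buildings defined over the subfield.
\end{abstract}

\section{Introduction}

A code is locally testable (an LTC) if reading a few random symbols of a word exposes it with probability proportional to its distance from the code. LTCs with constant rate, distance and locality were constructed by Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM} and by Panteleev and Kalachev \cite{PK}.

The introduction of \cite{DELLM} describes the construction that its authors had first aimed for. Take a finite quotient of the Bruhat--Tits building of $\SL_3$, such as a Ramanujan complex \cite{LSV}. Put a symbol on every triangle, and require the symbols around every edge to lie in a base code on the projective line. Garland's method \cite{Gar} derives global expansion of such a complex from its links alone, and the hope was to derive local testability in the same way. The missing step was local testability of the intermediate code at a vertex, which lives on the flags of a projective plane. Finding a base code with this property was left as an open problem, along with its analogue for higher-dimensional spherical buildings.

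We carry out this program in all dimensions, for residue fields with a suitable subfield. A \emph{finite quotient} of a building will mean its quotient by a type-preserving cocompact lattice whose nontrivial elements move every vertex by distance at least $3$. Such a quotient is a simplicial complex with the same links as the building.

\begin{theorem}\label{thm:main}
For every $n\ge2$ there is a constant $A$ with the following property. Let $p$ be a prime, $0<r<1$ and $\varepsilon>0$. Let $\ell$ be large enough in terms of $n,\varepsilon$, and let $h$ be large enough in terms of $n,p,\ell,r$. Put $s=p^h$ and $q=s^\ell$.

Let $X$ be any finite quotient of the Bruhat--Tits building of a split almost simple group of rank $n$ over a local field with residue field $\F_q$. Then there is an $\F_q$-linear code $C$, with one symbol on each of the $N$ top faces of $X$ and with parity checks around the faces of codimension one, such that:
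\begin{itemize}
\item $C$ has rate at least $r$ and distance at least $s^{-A}$.
\item A random parity check reads $s$ symbols, and rejects each word $w$ with probability at least $s^{-A}\dist(w,C)$.
\item $C$ is locally correctable from an $s^{-A}$ fraction of errors with $N^{\varepsilon}$ queries.
\end{itemize}
\end{theorem}

The parameters $s$ and $q$ do not depend on $X$. For fixed $n,p,\varepsilon$ one can take them polynomial in $1/(1-r)$. Ramanujan complexes of type $\tilde A_n$ exist for every $q$ and $n$ \cite{LSV}. The theorem applies to the partite ones, and each of the others has a partite cover of degree at most $n+1$. The proof uses neither the Ramanujan property nor any arithmetic information about the lattice.

The codes on the links are covered by the next statement.

\begin{theorem}\label{thm:spherical}
The conclusions of Theorem~\ref{thm:main} also hold when $X$ is the spherical building of a split reductive group of semisimple rank $n\ge 2$ over $\F_q$.
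\end{theorem}

Here the content is that distance, locality and detection probability are controlled by $s$ alone, however large $\ell$ is.

\subsection*{Expander codes on a building}

We describe the construction for $\SL_3$.

\paragraph{The base code.}
The triangles around an edge form a line $\PP^1(\F_q)$. We regard a word on this line as a homogeneous function $f$ of some degree $k$ on $\F_q^2\setminus\{0\}$, and require
\[
\sum_{t\in\F_s}f(v+tu)=0\qquad\text{for all linearly independent }v,u\in\F_q^2 .
\]
This is a homogeneous version of the lifted codes of Guo, Kopparty and Sudan \cite{GKS}. Its checks are invariant under $\mathrm{GL}_2(\F_q)$, so it can be placed on an edge without labelling the triangles. For most $k$ its rate is close to $1$. The degrees at different edges are made compatible by one character of the Iwahori subgroup.

\paragraph{The intermediate code.}
The plane over $\F_q$ contains many planes over $\F_s$. In such a subplane, consider the $s^3$ flags opposite a fixed flag. They split into $s^2$ checks at points, and also into $s^2$ checks at lines. This gives a dependency among the checks whose size does not grow with $q$.

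Now suppose that points and lines hold base codewords, and that these disagree on a small set of flags. After local improvements, a random dependency through a disagreement has a constant chance, depending only on $s$, of containing two disagreements that share neither a point nor a line. Expansion of the large plane says that such pairs are rare. When $q\gg s$, the two statements are compatible only if there are no disagreements. This is the main new step, and it appears in Section~\ref{sec:ranktwo}.

\paragraph{Propagation from local to global.}
An induction on the rank carries testability from the links of codimension two to all links, and then to the complex itself. The rate follows by counting constraints, since the base codes have high rate.

\subsection*{Codes on high dimensional expanders: background and techniques}

Our codes are higher-dimensional expander codes in the sense of \cite{Tan,SS}. Theorems that pass testability from links to a whole complex appear in \cite{DDHR,DELLM,FK,DLZ}. Section~\ref{sec:alg} is a version of that argument, included for completeness. The use of locally minimal configurations goes back to \cite{KKL}.

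The closest earlier works are those of Dinur, Liu and Zhang \cite{DLZ} and of Li \cite{Li}. In \cite{DLZ}, Reed--Solomon codes are placed on coset complexes whose links are affine parts of projective planes. Testability is proved for prime $q$ and degree below $q/4$, whereas the bound on the rate needs degree above $2q/3$. From degree about $q/2$ on, the required local agreement property is false \cite[Section 1.1.1]{Li}.

Li obtains good LTCs, of small constant rate, on simplicial coset complexes over a matrix algebra. These complexes are designed so that the intermediate codes are again tensor codes. Li also uses lifted codes to make the local testability constants depend on a subfield rather than on the degree of the complex, and we rely on the same idea. The good LTCs of Gay and Jeronimo \cite{GJ} live on quotients of products of trees, and also have tensor codes at the vertices. As far as we know, no good LTC was known on the quotients of an irreducible building of dimension at least two.

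Our analysis of the base code adapts the self-correction argument of \cite{RS,KS} and the monomial count of \cite{GKS}. Local correction of expander codes with $N^\varepsilon$ queries is due to Hemenway, Ostrovsky and Wootters \cite{HOW}, and Section~\ref{sec:lcc} follows their idea. Their codes, and those of \cite{GKS,KMRS}, do not come with a constant-query test.

\subsection*{What is not proved}

The question in \cite{DELLM} was phrased for a prime residue field, with Reed--Solomon codes as the intended base codes. Our method needs a subfield, and the prime case remains open. We do not improve the known tradeoffs between rate, distance and locality. Our exponent $A$ and the required field size are large, and we have not tried to reduce them.

\section{Preliminaries}

\subsection{Expander Graphs}

Two jointly distributed random variables $Y,Z$ with finite range define a weighted bipartite graph. Its second singular value $\sigma(Y,Z)$ is the least $\sigma\ge0$ such that
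\[
\|\E[\varphi(Y)\mid Z]\|_2\le\sigma\|\varphi(Y)\|_2
\]
for every real function $\varphi(Y)$ of mean zero. Equivalently, it is the largest correlation between a function of $Y$ and a function of $Z$. It is less than $1$ when the graph is connected. If events $\mathcal E,\mathcal E'$ are determined by $Y,Z$ respectively and have probabilities $\alpha,\alpha'$, then the expander mixing lemma gives
\begin{equation}\label{eq:mix}
\Pr[\mathcal E\cap\mathcal E']\le\alpha\alpha'+\sigma(Y,Z)\sqrt{\alpha\alpha'} .
\end{equation}

\subsection{Error Correcting Codes}

All codes are $\F_q$-linear. Weights and distances are relative to the length, and the zero code has distance $1$.

A code $C$ is \emph{$\kappa$-locally testable with $s$ queries} if some distribution on its parity checks of weight at most $s$ rejects every word $w$ with probability at least $\kappa\dist(w,C)$.

It is \emph{locally correctable from an $\eta$ fraction of errors with $Q$ queries} if there is a randomized procedure with the following property. Given a coordinate $x$ and access to a word within distance $\eta$ of a codeword $f$, it reads at most $Q$ symbols and returns $f(x)$ with probability at least $2/3$.

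\section{Buildings and Their Quotients}\label{sec:buildings}

We treat two cases together.
\begin{itemize}
\item \emph{Spherical case.} $G$ is the group of $\F_q$-points of a split connected reductive group of semisimple rank $n$, and $B$ is a Borel subgroup. We set $\Gamma=1$ and $m=n$.
\item \emph{Affine case.} $G$ is the type-preserving subgroup of a split almost simple group of rank $n\ge2$ over a local field with residue field $\F_q$, and $B$ is an Iwahori subgroup. The lattice $\Gamma<G$ defines a finite quotient as above, and $m=n+1$.
\end{itemize}
Let $X$ be the quotient of the building by $\Gamma$. Its top faces are called \emph{chambers}, and are indexed by $\Gamma\backslash G/B$. The vertices are colored by a set $S$ of $m$ types, and a chamber $x$ has one vertex $v_i(x)$ of each type $i$.

For $J\subseteq S$, the \emph{$J$-residue} of $x$ consists of the chambers that share with $x$ its vertices of all types outside $J$. Its \emph{rank} is $|J|$. Residues of rank one are \emph{panels}, and $\pi_i(x)$ denotes the $\{i\}$-residue of $x$. The set of all chambers is the residue of rank $m$. Call $J$ \emph{spherical} unless we are in the affine case and $J=S$.

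We use the following standard facts; see \cite{AB,Car}, and \cite[\S3]{Tits} for the affine case.

\begin{enumerate}
\item[(F1)] Any two chambers of a $J$-residue are joined by a sequence of moves inside panels with types in $J$. For spherical $J$, the $J$-residue of $\Gamma gB$ is in bijection with $gP_J/B$, where $P_J\supseteq B$ is the standard parabolic subgroup. Moreover $\Gamma\cap gP_Jg^{-1}=1$.

\item[(F2)] There is a surjection $B\to T$ onto the $\F_q$-points of a split torus. For spherical $J$, the group $P_J$ maps onto the group $M_J$ of $\F_q$-points of a split connected reductive group with maximal torus $T$ and simple roots $\alpha_i$, $i\in J$. The preimage of its Borel subgroup is $B$, and this is compatible with $B\to T$.

\item[(F3)] There are elements $y_i(t)\in P_{\{i\}}$, $t\in\F_q$, whose images in $M_J$ parametrize the root group of $-\alpha_i$, for every spherical $J\ni i$. For $\tau\in T$ these images satisfy $\tau y_i(t)\tau^{-1}=y_i(\alpha_i(\tau)^{-1}t)$. There is a homomorphism $\phi_i:\SL_2(\F_q)\to M_{\{i\}}$ with
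\[
\phi_i\begin{pmatrix}1&0\\t&1\end{pmatrix}=y_i(t),\qquad
\phi_i\begin{pmatrix}a&0\\0&a^{-1}\end{pmatrix}=\alpha_i^\vee(a),
\]
which maps the upper unipotent matrices onto the root group of $\alpha_i$. It identifies $\PP^1(\F_q)$ with a panel, and $M_{\{i\}}=\phi_i(\SL_2(\F_q))\,T$.

\item[(F4)] A residue of type $\{i,j\}$ is the set of flags of a generalized $d$-gon of order $(q,q)$, with $d\in\{2,3,4,6\}$. For a uniform chamber $x$ in it, $\sigma(v_i(x),v_j(x))\le\sqrt{3q}/(q+1)\le2/\sqrt q$ \cite{FH}.
\end{enumerate}

For example, take $\PGL_{n+1}$ over a local field with uniformizer $\varpi$, and let $[t]$ be a lift of $t\in\F_q$. Then $B$ comes from the invertible integral matrices that are upper triangular modulo $\varpi$. We have $y_i(t)=1+[t]E_{i+1,i}$ for $1\le i\le n$, and $y_0(t)=1+\varpi^{-1}[t]E_{1,n+1}$.

From now on assume $\sqrt q\ge4m$, and put
\[
\lambda=4/\sqrt q .
\]
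The next lemma is a form of Oppenheim's trickling-down theorem \cite{Opp}.

\begin{lemma}[Expansion]\label{lem:exp}
Let $x$ be uniform in a $J$-residue, let $i\in J$, and let $\emptyset\ne I\subseteq J\setminus\{i\}$. Then $\sigma\bigl(v_i(x),(v_j(x))_{j\in I}\bigr)\le\sqrt{|I|}\,\lambda$.
\end{lemma}

\begin{proof}
First let $|I|=1$. We show by induction that the bound in rank $|J|$ is $1/(\sqrt q/2-|J|+2)$, which is at most $\lambda$. Rank two is (F4).

Let $\lambda'<1$ be the bound in rank $|J|-1\ge2$, and let $\sigma$ be the maximum of $\sigma(v_i,v_j)$ over pairs of types in $J$. By (F1) the corresponding graphs are connected, so $\sigma<1$. Take $\varphi(v_i),\psi(v_j)$ of mean zero and norm one that attain $\sigma$, and a third type $k\in J$. Let $a,b\le\sigma$ be the norms of $\E[\varphi\mid v_k]$ and $\E[\psi\mid v_k]$. Conditioning on $v_k$ gives
\[
\sigma\le\lambda'\sqrt{(1-a^2)(1-b^2)}+ab\le\lambda'(1-ab)+ab\le\lambda'+(1-\lambda')\sigma^2 .
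\]
Since $\sigma<1$, this forces $\sigma\le\lambda'/(1-\lambda')$, which is the claimed bound.

For general $I$, let $\varphi(v_i)$ have mean zero, and reveal the vertices with types in $I$ one at a time. The successive changes in the conditional expectation of $\varphi$ are orthogonal. By the first case, applied in the residue of the vertices already revealed, each has squared norm at most $\lambda^2\|\varphi\|_2^2$.
\end{proof}

\section{Error Correcting Code on a Building}

Fix a subfield $\F_s\subseteq\F_q$ and a character $\chi:T\to\F_q^\times$, viewed also as a character of $B$. A \emph{word} is a function $f:G\to\F_q$ such that
\[
f(\gamma gb)=\chi(b)f(g)\qquad(\gamma\in\Gamma,\ g\in G,\ b\in B).
\]
By (F1), choosing a representative of each chamber identifies words with vectors in $\F_q^N$. Another choice rescales the coordinates. By (F2), for spherical $J$, the value $f(gg')$ with $g'\in P_J$ depends only on $g$ and the image of $g'$ in $M_J$.

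\begin{definition}[The code]
For $i\in S$, $g\in G$ and $c\in\F_q^\times$, the \emph{check} $(i,g,c)$ is the equation
\[
\sum_{t\in\F_s}f\bigl(g\,y_i(ct)\bigr)=0 .
\]
It reads $s$ chambers of one panel of type $i$, and its \emph{base} is the chamber of $g$. For a $J$-residue $R$, let $C_R$ consist of the words on $R$ that satisfy all checks with type in $J$ and base in $R$. The code $C$ is the case $J=S$.
\end{definition}

A \emph{random check} of the panel $g_0P_{\{i\}}/B$ is $(i,g_0g',c)$, with $g'\in M_{\{i\}}$ and $c\in\F_q^\times$ uniform.

\medskip\noindent
\textbf{Local test:} Pick a uniform type, a uniform panel of that type, and a random check of the panel. Accept if the check holds.

\begin{definition}[Base code]
Let $V=\F_q^2$ and $k\in\mathbb Z/(q-1)$. A function $f:V\setminus\{0\}\to\F_q$ with $f(av)=a^kf(v)$ for all $a\in\F_q^\times$ is a word of length $q+1$, indexed by $\PP^1(\F_q)$. The code $C^{(k)}$ consists of the words with $\sum_{t\in\F_s}f(v+tu)=0$ for all linearly independent $v,u$. A random check is given by a uniform such pair $(v,u)$, and its base is the point spanned by $v$.
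\end{definition}

Define $k_i$ by $\chi(\alpha_i^\vee(a))=a^{k_i}$.

\begin{lemma}\label{lem:panel}
A panel $\pi$ of type $i$ can be identified with $\PP^1(\F_q)$ so that $C_\pi$ becomes $C^{(k_i)}$, and a random check of $\pi$ becomes a random check of $C^{(k_i)}$ with the same base.
\end{lemma}

\begin{proof}
Let $\pi=g_0P_{\{i\}}/B$. Put $\tilde f(v)=f(g_0\phi_i(g))$, where $g\in\SL_2(\F_q)$ has first column $v$. By (F3) this is well defined and homogeneous of degree $k_i$. A uniform element of $M_{\{i\}}$ is $\phi_i(g)\tau$ with $g,\tau$ uniform. If $g$ has columns $v,v'$, then
\[
f\bigl(g_0\phi_i(g)\tau y_i(ct)\bigr)=\chi(\tau)\tilde f(v+tu),\qquad u=\alpha_i(\tau)^{-1}c\,v' .
\]
When $c$ is uniform, $(v,u)$ is a uniform linearly independent pair.
\end{proof}

\subsection{Properties of the Code}

\begin{lemma}[Rate]\label{lem:rate}
The rate of $C$ is at least $1-\sum_{i\in S}\codim(C^{(k_i)})/(q+1)$.
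\end{lemma}

\begin{proof}
There are $N/(q+1)$ panels of type $i$, and each imposes $\codim(C^{(k_i)})$ linear conditions.
\end{proof}

\begin{lemma}[Distance]\label{lem:dist}
Let $R$ have rank $j\ge2$. If the codes of its residues of rank $j-1$ have distance at least $\delta\ge2\lambda$, then $C_R$ has distance at least $\delta^2/2$.
\end{lemma}

\begin{proof}
Let $f\in C_R$ have weight $\omega>0$, and fix two types of $R$. For either type, the probability that $f$ is nonzero somewhere around the vertex of that type in a random chamber is at most $\omega/\delta$. Both events occur on the support of $f$. By \eqref{eq:mix}, $\omega\le\omega^2/\delta^2+\lambda\omega/\delta$, so $\omega\ge\delta^2/2$.
\end{proof}

For a word $w$ on a $J$-residue $R$, let
\[
\rho_R(w)=\sum_{i\in J}\ \E_{x\in R}\ \dist\bigl(w|_{\pi_i(x)},C_{\pi_i(x)}\bigr).
\]
We call $R$ \emph{$\kappa$-robust} if $\rho_R(w)\ge\kappa\dist(w,C_R)$ for all $w$.

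\begin{theorem}[Propagation]\label{thm:prop}
Let $R$ have rank $j\ge3$, and let $0<\kappa,\delta\le1$. Suppose that its residues of rank $j-1$ are $\kappa$-robust, that the codes of its residues of rank $j-2$ have distance at least $\delta$, and that $\lambda\le\kappa\delta^3/432$. Then $R$ is $(\kappa^2\delta^3/432)$-robust.
\end{theorem}

\subsection{Local Self-Correction Algorithm}\label{sec:alg}

We prove Theorem~\ref{thm:prop}. Fix three types of $R$, called $1,2,3$. In this subsection, vertices and edges have only these types, and probabilities refer to a uniform $x\in R$. For a vertex $v$, let $R_v$ be the residue formed by the chambers of $R$ that contain it, and let $\mu(v)=\Pr[x\in R_v]$.

The algorithm keeps a \emph{view} $w_v\in C_{R_v}$ at each vertex. An edge $uv$ is \emph{disputed} if $w_u$ and $w_v$ differ somewhere on $R_u\cap R_v$. In that case they differ on at least a $\delta$ fraction of this residue. Put
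\[
\Phi=\sum_{1\le i<i'\le3}\Pr[v_iv_{i'}\text{ is disputed}],\qquad
D(v)=\sum_{i'\ne i}\Pr[v_iv_{i'}\text{ is disputed}\mid v_i=v],
\]
where $i$ is the type of $v$. Then $D(v)\le2$ and $\sum_v\mu(v)D(v)=2\Phi$.

\begin{quote}
\textbf{Algorithm} (input: a word $w$ on $R$).
\begin{enumerate}
\item Let each $w_v$ be a codeword nearest to $w|_{R_v}$.
\item While some $w_v$ can be replaced so that $D(v)$ drops by at least $\delta/12$, replace it.
\end{enumerate}
\end{quote}
A step at $v$ lowers $\Phi$ by at least $\mu(v)\delta/12$, so the algorithm halts. Write $\rho=\rho_R(w)$.

\begin{proposition}\label{prop:close}
Initially $\Phi\le6\rho/(\kappa\delta)$. If $\Phi=0$ at the end, then $\dist(w,C_R)\le73\rho/(\kappa\delta^2)$.
\end{proposition}

\begin{proposition}\label{prop:gap}
At the end, either $\Phi=0$ or $\Phi\ge\kappa\delta^2/72$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:prop} from the propositions]
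If the final $\Phi$ is zero, use Proposition~\ref{prop:close}. Otherwise $6\rho/(\kappa\delta)\ge\kappa\delta^2/72$, so $\rho\ge\kappa^2\delta^3/432$, and $\dist(w,C_R)\le1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:close}]
For each type $i$, robustness shows that the initial views satisfy $\Pr[w_{v_i}(x)\ne w(x)]\le\rho/\kappa$. Two views at $x$ therefore differ with probability at most $2\rho/\kappa$, and each of the three terms of $\Phi$ is at most $2\rho/(\kappa\delta)$. It follows that the vertices ever modified have total measure at most $72\rho/(\kappa\delta^2)$.

If finally $\Phi=0$, the views glue to a word $z$. Every panel lies in some $R_v$, so $z\in C_R$. Comparing $z$ with $w$ through the initial views of type $1$ gives $\dist(w,z)\le\rho/\kappa+72\rho/(\kappa\delta^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Assume $\Phi>0$. Call $v$ \emph{heavy} if $D(v)\ge\delta/6$.

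\emph{Many vertices are heavy.} Some pair of types contributes at least $\Phi/3$ to $\Phi$. The two views of these types differ at $x$ with probability at least $\delta\Phi/3$. When they do, the third view differs from one of them, so two edges of $x$ are disputed. These two edges share a vertex $v$. Applying \eqref{eq:mix} in each $R_v$ gives
\[
\frac{\delta\Phi}3\le\sum_v\mu(v)\Bigl(\frac{D(v)^2}4+\frac{\lambda D(v)}2\Bigr)
\le\mu(\text{heavy})+\frac{\delta\Phi}{12}+\lambda\Phi .
\]
As $\lambda\le\delta/12$, the heavy vertices have measure at least $\delta\Phi/6$. Hence those of one type, say type $1$, have measure $H\ge\delta\Phi/18$.

\emph{A heavy vertex faces many disputes.} Let $v$ be heavy of type $1$, and put $o=\Pr[v_2v_3\text{ is disputed}\mid v_1=v]$. On $R_v$, define words $a(x)=w_{v_2(x)}(x)$ and $b(x)=w_{v_3(x)}(x)$. They differ on at most an $o$ fraction of $R_v$. The word $a$ is a codeword on all panels of $R_v$ of type other than $2$, and $b$ is a codeword on those of type $2$. Thus $\rho_{R_v}(a)\le o$.

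So some $z\in C_{R_v}$ has $\dist(a,z)\le o/\kappa$ and $\dist(b,z)\le2o/\kappa$. Replacing $w_v$ by $z$ would make $D(v)$ at most $3o/(\kappa\delta)$. The algorithm has halted, so $3o/(\kappa\delta)\ge\delta/12$, that is, $o\ge\kappa\delta^2/36$.

\emph{Conclusion.} By Lemma~\ref{lem:exp} and \eqref{eq:mix},
\[
\frac{\kappa\delta^2}{36}H\le\Pr[v_1\text{ is heavy and }v_2v_3\text{ is disputed}]\le H\Phi+\sqrt2\,\lambda\sqrt{H\Phi}.
\]
Dividing by $H$ gives $\kappa\delta^2/36\le\Phi+6\lambda/\sqrt\delta\le\Phi+\kappa\delta^2/72$.
\end{proof}

\section{Instantiating the Construction}

It remains to treat ranks one and two. For a word $e$ on a panel, let $\theta(e)$ be the probability that a random check fails. Let $\theta_x(e)$ be this probability conditioned on the base being $x$. Put
\[
\theta_0=\frac1{100s^2},\qquad\kappa_2=\frac1{800s^{15}} .
\]

\begin{lemma}[Good base codes]\label{lem:base}
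Let $s=p^h$ and $q=s^\ell$. Let $e$ be a homogeneous word of degree $k$, with support $\Delta\subseteq\PP^1(\F_q)$ and weight $\omega$.
\begin{enumerate}
\item[(i)] If $x\in\Delta$, then $\theta_x(e)\ge1-s\omega$. In particular $C^{(k)}$ has distance at least $1/s$.
\item[(ii)] $\E_x[\one_\Delta(x)\theta_x(e)]\ge\theta(e)/s$.
\item[(iii)] If $q\ge200s^2$ and $\theta(e)\le\theta_0$, then $\dist(e,C^{(k)})\le2\theta(e)$.
\item[(iv)] Let $L$ be the least integer with $p^L>2\ell$, and let $\beta=(1-p^{-2\ell L})^{\lfloor h/L\rfloor}$. Then $\sum_k\codim(C^{(k)})\le\beta q^2$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Good intermediate codes]\label{lem:two}
If $\lambda\le\kappa_2$, then every residue of rank two is $\kappa_2$-robust.
\end{lemma}

\begin{lemma}[Local correction]\label{lem:lcc}
If $q=s^\ell$ and $\sqrt q\ge4096\,m^4s^{2m}$, then $C$ is locally correctable from an $s^{-m}/16$ fraction of errors with $N^{15m/\ell}$ queries.
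\end{lemma}

These are proved in Sections \ref{sec:base}, \ref{sec:ranktwo} and \ref{sec:lcc}. None of them restricts the character $\chi$.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:spherical}]
Define
\[
\delta_1=1/s,\qquad\delta_j=\delta_{j-1}^2/2\quad(j\ge2),\qquad
\kappa_j=\kappa_{j-1}^2\delta_{j-2}^3/432\quad(j\ge3).
\]
Since $s\ge2$, all these numbers for $j\le m$ are at least $s^{-A'}$, where $A'$ depends only on $m$. So for $\ell$ large in terms of $m$ and $\varepsilon$, we have $\lambda\le\min(1/m,\delta_m,\kappa_m)$, the hypothesis of Lemma~\ref{lem:lcc} holds, and $15m/\ell\le\varepsilon$. In particular $q\ge200s^2$.

By Lemmas \ref{lem:base}(i) and \ref{lem:dist}, the codes of rank $j$ have distance at least $\delta_j$. By Lemma~\ref{lem:two} and Theorem~\ref{thm:prop}, residues of rank $j\ge2$ are $\kappa_j$-robust. Lemma~\ref{lem:base}(iii) gives $\theta(e)\ge\theta_0\dist(e,C_\pi)$ for every word $e$ on a panel $\pi$. Hence the local test rejects $w$ with probability at least
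\[
\frac{\theta_0}m\,\rho_X(w)\ge\frac{\theta_0\kappa_m}m\dist(w,C).
\]
Together with Lemma~\ref{lem:lcc}, this proves all the assertions except the one on the rate, for a suitable $A$.

For the rate, choose $\chi$ uniformly at random. The kernel of $\alpha_i^\vee:\F_q^\times\to T$ has order at most two, because $\alpha_i(\alpha_i^\vee(a))=a^2$. So $k_i$ is uniform in a subgroup of $\mathbb Z/(q-1)$ of index at most two. By Lemma~\ref{lem:base}(iv),
\[
\E_\chi\,\frac{\codim(C^{(k_i)})}{q+1}\le\frac{2\beta q^2}{q^2-1}\le3\beta .
\]
By Lemma~\ref{lem:rate}, some $\chi$ gives rate at least $1-3m\beta$, and this $\chi$ can be chosen independently of $\Gamma$. For fixed $p$ and $\ell$, the number $\beta$ decays exponentially in $h$. So the rate is at least $r$ once $h$ is large, and $s$ can be taken polynomial in $1/(1-r)$.
\end{proof}

\subsection{Good Base Codes}\label{sec:base}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
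(i) Fix the base $x$. For $t\ne0$, the point spanned by $v+tu$ is uniform among the other $q$ points, so it lies in $\Delta$ with probability at most $\omega$. If none of these points lies in $\Delta$, the sum equals $e(v)\ne0$.

(ii) A failed check reads a point of $\Delta$. For each $t\in\F_s$, the map $(v,u)\mapsto(v+tu,u)$ preserves both the distribution and the sum. A union bound over $t$ proves the claim.

(iii) Set $e(0)=0$. Call a pair $(v,u)\in V^2$ \emph{good} if $\sum_{t\in\F_s}e(v+tu)=0$. A uniform pair is dependent with probability at most $2/q$, so it fails to be good with probability $\theta'\le\theta(e)+2/q\le1/(50s^2)$. Put
\[
e_u(v)=-\sum_{t\in\F_s^\times}e(v+tu).
\]
Fix $v$, and let $u,u'\in V$ be uniform and independent. For $t\ne0$, each of the pairs $(v+tu,u')$ and $(v+tu',u)$ is uniform. If all are good, then
\[
e_u(v)=\sum_{t,t'\in\F_s^\times}e(v+tu+t'u')=e_{u'}(v).
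\]
So $e_u(v)$ takes a single value $z(v)$ with probability at least $1-2s\theta'>1/2$. Since $e_{au}(av)=a^ke_u(v)$, the function $z$ is homogeneous of degree $k$.

Next fix $v,v'\in V$. With probability at least $1-3s^2\theta'>0$ over $u,u'$, two things hold. First, $z(v+t'v')=e_{u+t'u'}(v+t'v')$ for all $t'\in\F_s$. Second, $(v+tu,v'+tu')$ is good for all $t\in\F_s^\times$. For such $u,u'$,
\[
\sum_{t'\in\F_s}z(v+t'v')=-\sum_{t\in\F_s^\times}\ \sum_{t'\in\F_s}e\bigl(v+tu+t'(v'+tu')\bigr)=0 .
\]
Thus $z\in C^{(k)}$.

If $e(v)\ne z(v)$, then $(v,u)$ fails to be good for more than half of all $u$. Hence $e-z$ has weight $\omega'\le2\theta'q^2/(q^2-1)\le1/(2s)$. Part (i), applied to $e-z$, now gives $\theta(e)=\theta(e-z)\ge\omega'/2$.

(iv) The space of all functions on $V\setminus\{0\}$ is the direct sum of its homogeneous parts, and scaling preserves the set of checks. So $\sum_k\codim(C^{(k)})$ is the rank of the checks on this space. This is at most the rank of the sums over all affine $\F_s$-lines in $V\cong\F_s^{2\ell}$.

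The monomials with exponents $0\le d_1,\dots,d_{2\ell}<s$ form a basis of the functions on $\F_s^{2\ell}$. Split the $h$ base-$p$ digit positions into $\lfloor h/L\rfloor$ blocks of length $L$ and a remainder. Suppose that in one block, at positions $a,\dots,a+L-1$, all digits of all the $d_j$ vanish. We claim that the monomial sums to zero on every line.

By Lucas' theorem, its restriction to a line is a combination of powers $t^{b}$ with $b=\sum_jb_j$, where the digits of $b_j$ are at most those of $d_j$. The sum of $t^b$ over $\F_s$ vanishes unless $b=i(s-1)$ for an integer $i\ge1$, and necessarily $i\le2\ell$. In that case $p^{a+L}$ divides $b+i=is$, and so it divides
\[
i+\sum_j\bigl(b_j\bmod p^{a+L}\bigr).
\]
This number lies between $1$ and $2\ell+2\ell(p^a-1)<p^{a+L}$, which is impossible. The claim follows.

The monomials with no such block form a $\beta$ fraction of the basis, so the rank is at most $\beta q^2$.
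\end{proof}

\section{Good Intermediate Codes}\label{sec:ranktwo}

We prove Lemma~\ref{lem:two}. Its hypothesis implies $q\ge200s^2$.

Let $R$ have type $\{1,2\}$. By (F2) we may work in $M=M_{\{1,2\}}$. In this section $B=UT$ and $P_1,P_2$ denote its Borel and minimal parabolic subgroups. Words are functions on $M$ with $f(gb)=\chi(b)f(g)$. For a set of chambers, $|\cdot|$ denotes its density in $R=M/B$.

\subsection{Dependencies from the Subfield}

Let $U^-$ be the unipotent subgroup opposite to $U$. It is the product, in a fixed order and with unique factorization, of the $d\le6$ negative root groups. Choose parametrizations $y_\alpha$ of these groups, indexed by the positive roots and extending $y_1,y_2$, for which Chevalley's commutator formula has integer coefficients. For $c=(c_1,c_2)\in(\F_q^\times)^2$, put
\[
Q_c=\Bigl\{\prod_{\alpha=n_1\alpha_1+n_2\alpha_2}y_\alpha\bigl(c_1^{n_1}c_2^{n_2}t_\alpha\bigr)\ :\ t_\alpha\in\F_s\Bigr\}.
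\]
By the commutator formula, $Q_c$ is a subgroup of order $s^d\le s^6$. Since $U^-\cap B=1$, the elements of a coset $gQ_c$ give distinct chambers. Since $U^-\cap P_i=y_i(\F_q)$, we have
\begin{equation}\label{eq:Q}
Q_c\cap P_i=y_i(c_i\F_s)\qquad(i=1,2).
\end{equation}

Suppose that $f_1$ satisfies all checks of type $1$, and $f_2$ all checks of type $2$. For either $i$, the set $gQ_c$ is a disjoint union of left cosets of $y_i(c_i\F_s)$, and each of these is a check of type $i$. So $e=f_1-f_2$ satisfies
\begin{equation}\label{eq:dep}
\sum_{u\in Q_c}e(gu)=0\qquad\text{for all }g,c .
\end{equation}

Let $\Delta$ be the support of $e$, and let $\omega=|\Delta|$. Write $\theta^i_x=\theta_x(e|_{\pi_i(x)})$. The following bound says that a disagreement rarely lies on failed checks of both types.

\begin{proposition}\label{prop:cross}
$\E_x\bigl[\one_\Delta(x)\,\theta^1_x\,\theta^2_x\bigr]\le s^{12}\,\omega(\omega+\lambda)$.
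\end{proposition}

Choose $g\in M$ and $c$ uniformly. Let $\mathcal E$ be the event that $gB\in\Delta$ and that $e$ fails both checks $(1,g,c_1)$ and $(2,g,c_2)$. Call two chambers \emph{far} if no panel contains both. The proposition follows from three claims.

\begin{claim}\label{cl:ind}
$\Pr[\mathcal E]=\E_x[\one_\Delta(x)\theta^1_x\theta^2_x]$.
\end{claim}

\begin{proof}
We need the two failures to be independent given the base $x=g_0B$. Write $g=g_0u\tau$ with $u\in U$ and $\tau\in T$ uniform. By (F3),
\[
e\bigl(g\,y_i(c_it)\bigr)=\chi(\tau)\,e\bigl(g_0u\,y_i(c_i't)\bigr),\qquad c_i'=\alpha_i(\tau)^{-1}c_i .
\]
Let $U_i\le U$ be the unipotent radical of $P_i$. It is normal in $P_i$, and $e$ is right invariant under it. So the failure of the $i$-th check depends only on $c_i'$ and on the image of $u$ in $U/U_i\cong\F_q$. The homomorphism $U\to U/U_1\times U/U_2$ is onto, and $(c_1',c_2')$ is uniform and independent of $u$. The two failures are therefore independent.
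\end{proof}

\begin{claim}\label{cl:far}
If $\mathcal E$ occurs, then $gQ_c$ contains two far chambers of $\Delta$.
\end{claim}

\begin{proof}
Suppose not. Let $\Lambda_i$ be the set of chambers read by the check $(i,g,c_i)$. Every chamber of $\Delta$ in $gQ_c$ shares a panel with $gB$, so by \eqref{eq:Q} it lies in $\Lambda_1\cup\Lambda_2$. For $t,t'\ne0$, the element $y_1(t)^{-1}y_2(t')$ is in neither $P_1$ nor $P_2$. Thus any chamber of $\Lambda_1\setminus\{gB\}$ is far from any chamber of $\Lambda_2\setminus\{gB\}$.

It follows that all chambers of $\Delta$ in $gQ_c$ lie in a single $\Lambda_i$. By \eqref{eq:dep}, the check $(i,g,c_i)$ then holds, contrary to $\mathcal E$.
\end{proof}

\begin{claim}\label{cl:rare}
The probability that $gQ_c$ contains two far chambers of $\Delta$ is at most $s^{12}\omega(\omega+\lambda)$.
\end{claim}

\begin{proof}
Fix $c$, and fix $u,u'\in Q_c$ whose chambers are far. Their Weyl distance has an alternating reduced word $i_1\cdots i_j$ with $2\le j\le6$. By the Bruhat decomposition, $(guB,gu'B)$ is uniform among the pairs at this Weyl distance. Such a pair is sampled by starting at a uniform chamber and moving, for $i=i_1,\dots,i_j$, to a uniform \emph{other} chamber of the current panel of type $i$.

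Let $\mathsf A_i$ be the operator that averages over panels of type $i$. One move has transition matrix
\begin{equation}\label{eq:T}
\mathsf T_i=\frac{(q+1)\mathsf A_i-\mathrm{Id}}q ,
\end{equation}
which is entrywise at most $(1+1/q)\mathsf A_i$. The $\mathsf A_i$ are orthogonal projections, and by (F4) both $\mathsf A_1\mathsf A_2$ and $\mathsf A_2\mathsf A_1$ have norm at most $\lambda$ on functions of mean zero. Hence
\[
\Pr[guB,\,gu'B\in\Delta]\le(1+1/q)^6\,\langle\one_\Delta,\mathsf A_{i_1}\cdots\mathsf A_{i_j}\one_\Delta\rangle\le2(\omega^2+\lambda\omega).
\]
There are at most $s^{12}/2$ unordered pairs $\{u,u'\}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:two}}

Given a word $w$ on $R$, obtain $f_i$ by replacing $w$ with a nearest base codeword on each panel of type $i$. Then $e=f_1-f_2$ has weight at most $\rho=\rho_R(w)$. If $\rho\ge\kappa_2$ there is nothing to prove, so assume $\rho<\kappa_2$.

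Call a panel \emph{heavy} if $e$ has weight more than $1/(2s)$ on it. Repeat the following step for as long as possible.
\begin{quote}
Find a heavy panel $\pi$ with $\theta(e|_\pi)\le\theta_0$, and a codeword $z\in C_\pi$ nearest to $e|_\pi$. If $\pi$ has type $1$, subtract $z$ from $f_1$. If it has type $2$, add $z$ to $f_2$.
\end{quote}
Each $f_i$ continues to satisfy all checks of type $i$. By Lemma~\ref{lem:base}(iii), the weight of $e$ on $\pi$ falls to at most $2\theta_0\le1/(4s)$, so the weight of $e$ on $R$ falls by at least $|\pi|/(4s)$. The process therefore stops, and the modified panels cover at most a $4s\rho$ fraction of $R$.

We show that $e=0$ at the end. Let $\Delta$ and $\omega\le\rho$ now refer to the final $e$. Let $H_i$ be the union of the heavy panels of type $i$. Then $|H_i|\le2s\omega$, and \eqref{eq:mix} gives
\begin{equation}\label{eq:both}
|H_1\cap H_2|\le4s^2\omega(\omega+\lambda).
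\end{equation}
By Lemma~\ref{lem:base}(i), we have $\theta^i_x\ge1/2$ for $x\in\Delta\setminus H_i$. Every heavy panel has $\theta(e|_\pi)>\theta_0$, so Lemma~\ref{lem:base}(ii) gives
\[
\E_x\bigl[\one_{\Delta\cap H_i}(x)\,\theta^i_x\bigr]\ge\frac{\theta_0}s|H_i| .
\]
We add up the contributions of the chambers of $\Delta$ that lie in neither $H_i$, in $H_1$ only, and in $H_2$ only:
\begin{align*}
\E_x\bigl[\one_\Delta(x)\theta^1_x\theta^2_x\bigr]
&\ge\frac14\,|\Delta\setminus(H_1\cup H_2)|+\frac12\sum_{i=1,2}\Bigl(\frac{\theta_0}s|H_i|-|H_1\cap H_2|\Bigr)\\
&\ge\frac{\theta_0}{2s}\,\omega-|H_1\cap H_2| .
\end{align*}
Combining this with Proposition~\ref{prop:cross} and \eqref{eq:both} yields
\[
\frac\omega{200s^3}\le(s^{12}+4s^2)\,\omega(\omega+\lambda)\le2s^{12}\omega(\omega+\lambda).
\]
If $\omega>0$, then $\omega+\lambda\ge2\kappa_2$. This contradicts $\omega<\kappa_2$ and $\lambda\le\kappa_2$.

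So the final words $f_1$ and $f_2$ are equal, and lie in $C_R$. Their distance from $w$ is at most $\rho+4s\rho\le\rho/\kappa_2$. \qed

\section{Local Correction}\label{sec:lcc}

We prove Lemma~\ref{lem:lcc}. Number the types $1,\dots,m$, and define $\mathsf A_i$ and $\mathsf T_i$ on all of $X$ as in \eqref{eq:T}.

A random check of type $i$ with base $x$ expresses $f(x)$ linearly through $s-1$ other symbols, for every $f\in C$. Each of them is uniform in $\pi_i(x)\setminus\{x\}$. A \emph{sweep} from $x$ makes this substitution with type $1$, then with type $2$ at each resulting chamber, and so on up to type $m$, always with fresh randomness. It expresses $f(x)$ through at most $s^m$ symbols, which we call its leaves. Each leaf is distributed as one step from $x$ of the walk $\mathsf P=\mathsf T_1\cdots\mathsf T_m$.

\begin{claim}
On functions of mean zero, $\mathsf P$ has norm at most $m^2\lambda$.
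\end{claim}

\begin{proof}
Let $\mathsf E_j$ average over residues of type $\{1,\dots,j\}$. Within such a residue, $\mathsf E_{j-1}$ is conditioning on $v_j$, and $\mathsf A_j$ is conditioning on $v_1,\dots,v_{j-1}$. Lemma~\ref{lem:exp} gives $\|\mathsf E_{j-1}\mathsf A_j-\mathsf E_j\|\le\sqrt{j-1}\,\lambda$. Summing over $j$,
\[
\|\mathsf A_1\cdots\mathsf A_m-\mathsf E_m\|\le(m-1)^2\lambda .
\]
Finally, $\|\mathsf T_i-\mathsf A_i\|\le1/q\le\lambda$, and all the $\mathsf T_i$ and $\mathsf A_i$ are contractions.
\end{proof}

Put $\eta=s^{-m}/16$ and $\nu=\lceil8\ln(1/\eta)\rceil$. The corrector of depth $0$ reads the requested symbol. The corrector of depth $j+1$ performs $\nu$ independent sweeps, evaluates their leaves with the corrector of depth $j$, and returns the most common result.

Let $Y_0$ be the set of corrupted chambers, with density $|Y_0|\le\eta$. Define
\[
Y_{j+1}=\{x:(\mathsf P\one_{Y_j})(x)>2\eta\}.
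\]
By the claim and Chebyshev's inequality, $|Y_j|\le\eta$ implies
\[
|Y_{j+1}|\le\frac{m^4\lambda^2}{\eta^2}|Y_j|=\frac{4096\,m^4s^{2m}}q|Y_j|\le q^{-1/2}|Y_j| .
\]
Thus $Y_j$ is empty for $j=\lfloor2\log_qN\rfloor+1$.

We show by induction that at every $x\notin Y_j$ the corrector of depth $j$ errs with probability at most $\eta$. This is clear for $j=0$. If $x\notin Y_{j+1}$, each leaf is evaluated wrongly with probability at most $2\eta+\eta$. A sweep then errs with probability at most $3\eta s^m<1/4$. By Hoeffding's inequality, the vote errs with probability at most $e^{-\nu/8}\le\eta$.

Since $m\ge2$ and $\nu\le25s^m$, we have $\nu s^m\le s^{5m}$. Since $N\ge q$, the required depth is at most $3\log_qN$. The number of queries is therefore at most $s^{15m\log_qN}=N^{15m/\ell}$. \qed

\end{document}
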